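\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{Yau}{Yau's conjecture}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\n}{\mathbf n}
\newcommand{\cC}{\mathbf C}
\newcommand{\cJ}{\mathbf J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\title[A uniform improvement of the Choi--Wang bound]{A uniform improvement of the Choi--Wang bound for embedded minimal hypersurfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

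\begin{abstract}
We prove that the first eigenvalue of every closed embedded minimal hypersurface $\Sigma^m$ of $S^{m+1}$ satisfies
$$\lambda_1\ge \frac m2+\varepsilon(m),$$
where $\varepsilon(m)>0$ depends only on $m$. Nothing is assumed about the curvature, the volume or the topology of $\Sigma$. More generally, the Choi--Wang estimate has a uniform gap in every closed manifold of positive Ricci curvature, and the gap depends only on the ambient manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The position vector $F$ of a closed minimal hypersurface $\Sigma^m\subset S^{m+1}$ satisfies $\Delta^\Sigma F=-mF$. Hence the first nonzero eigenvalue $\lambda_1$ of $\Sigma$ is at most $m$. Yau \cite{Yau} asked whether embeddedness forces equality.

\begin{Yau}
If $\Sigma^m\subset S^{m+1}$ is closed, embedded and minimal, then $\lambda_1=m$.
\end{Yau}

Choi and Wang \cite{CW} deduced $\lambda_1\ge m/2$ from Reilly's formula \cite{Re}, using only that the ambient Ricci curvature is at least $m$. The conjecture is known for certain symmetric surfaces (Choe and Soret \cite{CS}), for isoparametric hypersurfaces (Tang and Yan \cite{TY}), and whenever the norm $|A|$ of the second fundamental form is constant (Chen \cite{Ch}). Chen also records a proposed general proof by Zeng; the later papers \cite{GY,Z3} treat the conjecture as open.

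For general $\Sigma$, the bound $m/2$ has been improved by Zhao \cite{Z1,Z2}, by Duncan, Sire and Spruck \cite{DSS}, by Jim\'enez, Tapia Chinchay and Zhou \cite{JTZ}, and by Yu \cite{Yu}. All these gaps depend on $|A|$. The one in \cite{Z2}, for example, has order $(1+|A|_{\min})/|A|_{\max}$, which tends to zero along doublings. As is stressed in \cite{Z2}, what has been missing is a gap that depends only on $m$. We obtain such a gap, in the full setting of Choi and Wang.

\begin{thm}[Main theorem]\label{main}
Let $M^{m+1}$, $m\ge2$, be a closed connected Riemannian manifold with $\Ric\ge m$. There is $\varepsilon(M)>0$ such that every closed embedded minimal hypersurface $\Sigma\subset M$ satisfies
$$\lambda_1\ge\frac m2+\varepsilon(M).$$
\end{thm}

The case relevant to Yau's conjecture is the following.

\begin{thm}\label{sphere}
For each $m\ge2$ there is $\varepsilon(m)>0$ such that $\lambda_1\ge \frac m2+\varepsilon(m)$ for every closed embedded minimal hypersurface of $S^{m+1}$.
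\end{thm}

The proof does not pass to a limit of hypersurfaces. The constant it gives is small, and we have not computed it. In particular we do not prove Yau's conjecture, and the following weaker question also remains.

\begin{problem}
Can one take $\varepsilon(m)=cm$ with an absolute constant $c>0$?
\end{problem}

The main theorem rests on two auxiliary results. Embed $M$ isometrically in $\mathbb R^N$. Let $\n$ be a unit normal of $\Sigma$ in $M$, and let $\nabla$ and $D$ denote differentiation on $\Sigma$ and on $M$. For $\psi\in C^1(\Sigma)$, and for fields $Y=(Y_i)$ and $Z=(Z_{ijk})$ on $M$ with indices in $\{1,\dots,N\}$, put
\begin{equation}\label{curl}
\langle \cC_\psi,Z\rangle=-\int_\Sigma\psi\,\n_k(\n_j\nabla_i-\n_i\nabla_j)Z_{ijk},
\qquad \langle \cJ_\psi,Y\rangle=-\int_\Sigma\psi\,\nabla_iY_i .
\end{equation}
Thus $\cC_\psi$ is the curl of the tensor measure $\psi\,\n\otimes\n\,d\sigma$, where $\sigma$ is the area measure of $\Sigma$. Taking $Z_{ijk}=Y_i\delta_{jk}$ shows that $\cJ_\psi$ is a trace of $\cC_\psi$.

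We may assume that $\Sigma$ separates $M$ (see Section \ref{prel}). Let $\Lambda$ be the sum of the Dirichlet-to-Neumann maps of the two sides. The first result says that if $\lambda_1$ is close to $m/2$, then some approximate eigenfunction has small curl.

\begin{thm}\label{extract}
Suppose that $\lambda_1\le m/2+\delta$ with $0<\delta\le1$. Then there are a number $t_0>0$, a function $f\in C^\infty(\Sigma)$ with $\int_\Sigma f=0$ and $\int_\Sigma f^2=1$, a vector field $\Xi$ on $\Sigma$ and a function $\cR\ge0$ on $M$ with the following properties, where $C=C(M)$.
\begin{enumerate}
\item[(a)] $\int_\Sigma\nabla f\cdot\nabla\xi=\frac m2\int_\Sigma f\xi+\int_\Sigma\Xi\cdot\nabla\xi$ for all $\xi\in C^1(\Sigma)$.
\item[(b)] For $0\le t\le t_0$, the function $g=(1+t\Lambda)^{m+2}f$ satisfies
$$\int_\Sigma\big(g^2+|\nabla g|^2+t_0\,g\Lambda g\big)\le C.$$
\item[(c)] For all Lipschitz fields $Y$ and $Z$, with $Y$ tangent to $M$,
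$$\Big|\int_\Sigma\nabla f\cdot Y\Big|\le\int_M\cR(|DY|+|Y|),\qquad
|\langle\cC_f,Z\rangle|\le\int_M\cR(|DZ|+|Z|)+C\int_\Sigma|f||Z|.$$
\item[(d)] $\int_\Sigma|\Xi|^2+t_0^{-1}\int_M\cR^2\le C\delta^{1/4}$.
\end{enumerate}
\end{thm}

The second result says that the curl controls the angle between nearby sheets of $\Sigma$. Write $d=|x-y|$ and $\omega=|\n(x)\wedge\n(y)|$. For $\ell>0$ set
$$k_\tau=\frac{e^{-d^2/4\tau}}{(4\pi\tau)^{(m+1)/2}},\qquad a(\tau)=\Big(1+\frac{\sqrt\tau}{\ell}\Big)^{-3},$$
$$\Gamma=\Gamma_\ell=\int_0^\infty a\,k_\tau\,d\tau,\qquad \widetilde\Gamma=\int_0^\infty(-a')\,k_\tau\,d\tau .$$
Kernels act on measures, and on functions on $\Sigma$ by integration against $\sigma$.

\begin{thm}\label{tilt}
For nonnegative $p,\phi\in C^1(\Sigma)$, and with $C=C(M)$,
\begin{align*}
\iint_{\Sigma\times\Sigma}\widetilde\Gamma\,\omega^2\phi(x)p(y)\le{}&\tfrac12\langle\cC_\phi,\Gamma\cC_p\rangle+\langle\cJ_\phi,\Gamma\cJ_p\rangle\\
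&-\int_\Sigma\nabla\phi\cdot\nabla\Gamma p-\int_\Sigma\nabla p\cdot\nabla\Gamma\phi+C\int_\Sigma\phi\,\Gamma p.
\end{align*}
\end{thm}

To prove the main theorem we take for $p$ a cut-off function around one value of $f$. At each point we work at the scale $\ell$ at which $\Gamma_\ell p$ is a small multiple of $t_0$. This scale replaces the width of the tubular neighborhood in \cite{Z2}, and a ball of radius $\ell$ may meet any number of sheets. Theorem \ref{tilt} shows that the scale varies slowly along $\Sigma$ and that the sheets in such a ball are nearly parallel. Since $f$ is nearly constant on the ball, $\nabla f$ is then close to its average over the sheets. That average is small by Theorem \ref{extract}(c), which contradicts the equation in Theorem \ref{extract}(a).

The plan of estimating the Hessian term in Reilly's formula is common to \cite{Z1,DSS,JTZ,Z2}, and we take the two-sided map $\Lambda$ from \cite{Z2}. Reilly's formula for the single-layer potential of an eigenfunction appears in \cite{Ch}. We also use a square function argument for accretive operators \cite{Mc}, Huisken's monotonicity computation \cite{Hu} and Widman's hole-filling \cite{Wi}.

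Section \ref{prel} collects the tools. Theorems \ref{extract}, \ref{tilt} and \ref{main} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}.

\section{Preliminaries}\label{prel}

The universal cover of $M$ is compact. The preimage of $\Sigma$ in it is connected by Frankel's theorem \cite{Fr}, and its first eigenvalue is at most that of $\Sigma$. So we assume that $M$ is simply connected. Then $\Sigma$ divides $M$ into two domains.

The constants $C,c>0$ depend only on $M$. We write $B_s(x)=\{y\in M:|x-y|<s\}$ and $L=-\Delta^\Sigma$, and $\Delta$ is the Laplacian of $M$. For functions on $\Sigma$, the symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\sigma)$.

Let $\cH h$ be the harmonic extension of $h$ to both sides of $\Sigma$. Then $-\Delta\cH h=(\Lambda h)\sigma$ and $\langle h,\Lambda h\rangle=\int_M|D\cH h|^2$. The operator $\Lambda$ is self-adjoint, elliptic of order one, and invertible on functions of mean zero. Put $\cL=L-m/2$. When Reilly's formulas for $u=\cH h$ on the two sides are added, the terms containing $A$ cancel, and
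\begin{equation}\label{reilly}
2\langle\cL h,\Lambda h\rangle=\int_{M\setminus\Sigma}|D^2u|^2+(\Ric-m)(Du,Du)\ge0 .
\end{equation}
This gives the theorem of Choi and Wang: the form $Q(h)=\langle\cL h,h\rangle$ is nonnegative on functions of mean zero.

\begin{prop}\label{resolvent}
The resolvent $P=(1+t\Lambda)^{-1}$ is a symmetric Markov operator. It satisfies $Q(Ph)\le Q(h)$ if $h$ has mean zero, and $\|\nabla Ph\|\le\|\nabla h\|$ for all $h\in H^1(\Sigma)$.
\end{prop}

\begin{proof}
The first claim is the maximum principle. If $h=y+t\Lambda y$ has mean zero, then $Q(h)=Q(y)+2t\langle\cL y,\Lambda y\rangle+t^2Q(\Lambda y)\ge Q(y)$. Adding $\frac m2\|h\|^2\ge\frac m2\|y\|^2$ gives the last claim.
\end{proof}

The mean curvature vector $\vec H$ of $\Sigma$ in $\mathbb R^N$ is bounded and normal to $M$. So the monotonicity formula \cite{Si} gives
\begin{equation}\label{mono}
\sigma(B_s(x))\le C(s/r)^m\sigma(B_r(x)),\qquad s\le r\le \operatorname{diam}M+1 .
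\end{equation}
For $\ell\le1$ write $\|Z\|_\ell^2=\int_M|DZ|^2+\ell^{-2}|Z|^2$. Suppose that a measure $\mu$ satisfies $\mu(B_s)\le bs^m$ for all balls of radius $s\le\ell$. The Meyers--Ziemer inequality \cite{MZ} says that $\int|h|\,d\mu\le Cb\int_M(|Dh|+|h|/\ell)$. Hence
\begin{equation}\label{trace}
\int|Z|^2d\mu\le Cb\ell\,\|Z\|_\ell^2 .
\end{equation}

Direct integration shows that $\Gamma$ is a decreasing function of $d$, comparable to $d^{1-m}(1+d/\ell)^{-3}$, and that $|D^i\Gamma|\le Cd^{-i}\Gamma$ for $i\le2$. Also $\widetilde\Gamma\ge cd^{-2}\Gamma$ for $d\ge\ell$, and $\widetilde\Gamma\ge c\ell^{-m-1}$ for $d\le\ell$.

\begin{prop}\label{kernels}
Let $\Psi(x,y)$ be a smooth function of $d^2$, let $\psi\in C^1(\Sigma)$ and let $x\in\Sigma$. Denote by $\top$ the projection onto $T_x\Sigma$, by $\partial_\n$ the normal derivative at $y$, and by $\Psi'$ the derivative in $d$. Then
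\begin{equation}\label{grad}
\big|\nabla(\Psi\psi)-(\Psi\nabla\psi)^\top\big|(x)\le\int_\Sigma|\psi|\big(\omega|\partial_\n\Psi|+C|\Psi|+Cd^2|\Psi'|\big)\,d\sigma(y).
\end{equation}
For $x\in M$, the kernel $k_\tau$ satisfies, as a function of $y\in\Sigma$,
\begin{equation}\label{huisken}
(\partial_\n k_\tau)^2/k_\tau\le\partial_\tau k_\tau+k_\tau/2\tau+Lk_\tau+Ck_\tau .
\end{equation}
Finally, for $\ell\le1$ and every measure $T$,
\begin{equation}\label{mapping}
\|\Gamma T\|_\ell\le C\sup\{\langle T,Z\rangle:\|Z\|_\ell\le1\}.
\end{equation}
\end{prop}

\begin{proof}
Regard a unit vector $X\in T_x\Sigma$ as a constant vector. The derivative of $\Psi$ along $X$ in $x$ is minus its derivative along $X$ in $y$. At $y$, split $X$ into three parts. The part tangent to $\Sigma$ is integrated by parts, which gives $X\cdot\Psi\nabla\psi$ and a term containing $\vec H$. The part along $\n(y)$ has length at most $\omega$. The part normal to $M$ has length $O(d)$, and the derivative of $\Psi$ normal to $M$ is $O(d|\Psi'|)$. This proves \eqref{grad}.

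Let $\zeta$ be the component of $y-x$ normal to $T_y\Sigma$. Then
$$\partial_\tau k_\tau+k_\tau/2\tau+Lk_\tau=k_\tau\big(|\zeta/2\tau+\vec H/2|^2-|\vec H|^2/4\big),$$
and \eqref{huisken} follows because $\vec H\perp\n$.

By Schur's test, $(1-\tau\Delta)k_\tau(1-\tau\Delta)$ is bounded on $L^2(M)$, uniformly in $\tau$. Hence $|\langle k_\tau T,T'\rangle|\le C\|(1-\tau\Delta)^{-1}T\|_{L^2(M)}\|(1-\tau\Delta)^{-1}T'\|_{L^2(M)}$. Since $\int_0^\infty a(1+\tau\nu)^{-2}d\tau\le C/(\nu+\ell^{-2})$ for $\nu\ge0$, the Cauchy--Schwarz inequality and the spectral theorem give \eqref{mapping}.
\end{proof}

\section{Proof of Theorem \ref{extract}}\label{s3}

For smooth $h$ of mean zero, let $v_h$ solve $\Delta v_h=h\sigma$ with $\int_Mv_h=0$. Let $V_h$ be its Hessian on $M\setminus\Sigma$, and put
$$|h|_-^2=\langle h,\Lambda^{-1}h\rangle=\int_M|Dv_h|^2,\qquad \mathfrak b(h)=2\langle\cL h,\Lambda^{-1}h\rangle .$$
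Applying \eqref{reilly} to $\Lambda^{-1}h$ gives $\mathfrak b(h)=\int_M|V_h|^2+(\Ric-m)(Dv_h,Dv_h)$.

\begin{lem}\label{potential}
The inequalities of Theorem \ref{extract}(c) hold for $h$, with $\cR=C(|V_h|+|v_h|)$. Moreover $\int_Mv_h^2\le C\big(\mathfrak b(h)+|\cL h|_-^2\big)$.
\end{lem}

\begin{proof}
Write $v=v_h$ and $V=V_h$. The gradient of $v$ jumps by $h\n$ across $\Sigma$. So, as distributions,
$$h\,\n\otimes\n\,\sigma=D^2v-V .$$
Up to a measure bounded by $C|h|\sigma$, which comes from the second fundamental form of $M$, the measure $\cC_h$ is the covariant curl of the left side. By the Ricci identity, the curl of $D^2v$ is a contraction of $Dv$ with the curvature tensor. One integration by parts now gives the bound for $\cC_h$.

By minimality, $\int_\Sigma\nabla h\cdot Y=-\int_\Sigma h(\dv Y-\n\cdot D_\n Y)$. The Ricci identity turns this into
\begin{equation}\label{divV}
\int_\Sigma\nabla h\cdot Y=-\int_MV\cdot DY-\int_M\Ric(Dv,Y),
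\end{equation}
which gives the other bound. Both bounds extend from smooth to Lipschitz fields, since $\cC_h$ is a measure.

Now take $Y=D\psi$, where $\Delta\psi=v$. Since $\langle h,\psi\rangle=\int_Mv^2=-\int_MDv\cdot D\psi$, we obtain
$$\frac m2\int_Mv^2=\langle\cL h,\psi\rangle+\int_MV\cdot D^2\psi+\int_M(\Ric-m)(Dv,D\psi).$$
The right side is at most $C\big(|\cL h|_-+\mathfrak b(h)^{1/2}\big)\|v\|_{L^2(M)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extract}]
Let $f_0$ be a first eigenfunction with $\|f_0\|=1$, so that $Q(f_0)\le\delta$. Put
$$P_s=(1+s\Lambda)^{-1},\qquad \varphi_s=s\Lambda P_s^2f_0,\qquad f_s=s\Lambda P_s^{m+3}\varphi_s .$$
We have $s\partial_sP_sf_0=-\varphi_s$ and $P_sf_0=\varphi_s+P_s^2f_0$. So \eqref{reilly} gives $-s\partial_sQ(P_sf_0)\ge2Q(\varphi_s)$, and therefore $\int_0^\infty Q(\varphi_s)\,ds/s\le\delta/2$.

By the spectral theorem, the integrals of $\|\varphi_s\|^2$, $s\langle\varphi_s,\Lambda\varphi_s\rangle$ and $\|f_s\|^2$ against $ds/s$ are positive constants depending only on $m$. Hence, for some $s=t_0$,
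$$\|\varphi_s\|^2+s\langle\varphi_s,\Lambda\varphi_s\rangle+Q(\varphi_s)/\delta\le C\|f_s\|^2 .$$
Divide $f_{t_0}$ and $\varphi_{t_0}$ by $\|f_{t_0}\|$, and call the results $f$ and $\varphi$. If $t=\kappa t_0$ with $0\le\kappa\le1$, then
$$g=(\kappa+(1-\kappa)P_{t_0})^{m+2}(1-P_{t_0})\varphi,\qquad \Lambda^{-1}f=t_0P_{t_0}^{m+3}\varphi .$$
Proposition \ref{resolvent} gives (b), and also
$$Q(f)\le C\delta,\qquad\|\Lambda^{-1}f\|\le Ct_0,\qquad\mathfrak b(f)\le2Q(f)^{1/2}Q(\Lambda^{-1}f)^{1/2}\le C\delta t_0 .$$
Since $|\langle\cL f,\xi\rangle|\le Q(f)^{1/2}\|\nabla\xi\|$, property (a) holds with $\|\Xi\|^2\le C\delta$.

By Lemma \ref{potential}, it remains to bound $\int_Mv_f^2$. Let $T=\delta^{-1/2}$ and $h=(1+T\cL)^{-1}f$. Then
$$|h|_-^2+T\,\mathfrak b(h)+T^2|\cL h|_-^2=|f|_-^2\le Ct_0 ,$$
so $\int_Mv_h^2\le C\delta^{1/2}t_0$. Moreover $\|f-h\|^2\le TQ(f)\le C\delta^{1/2}$. As $|h|_-\le|f|_-$, we get
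$$|f-h|_-^2\le2\langle f-h,\Lambda^{-1}f\rangle\le C\delta^{1/4}t_0.$$
The Poincar\'e inequality on $M$ now gives $\int_Mv_f^2\le C\delta^{1/4}t_0$.
\end{proof}

\section{Proof of Theorem \ref{tilt}}\label{s4}

Fix $x,y\in\Sigma$, and put $e=\n(x)$, $e'=\n(y)$ and $\varrho=e\cdot e'$, so that $\omega^2=1-\varrho^2$. Let $\Pi_x$ be the projection onto $T_xM$. The Euclidean Hessian of $k_\tau$ is
$$\mathsf k=k_\tau\Big(\frac{(x-y)\otimes(x-y)}{4\tau^2}-\frac I{2\tau}\Big).$$
We write $\simeq$ for equality up to $O(k_{2\tau})$.

The components of $x-y$ normal to $M$, at $x$ or at $y$, are $O(d^2)$. The vectors $e'-\Pi_xe'$ and $e-\Pi_ye$ are $O(d)$, and are normal to $M$ at $x$ and at $y$ respectively. Also $\tr(\Pi_x\Pi_y)=m+1+O(d^2)$. Therefore
$$\tr(\Pi_x\mathsf k\Pi_y)\simeq\tr(\Pi_x\mathsf k)\simeq\tr(\Pi_y\mathsf k)\simeq\partial_\tau k_\tau .$$
Likewise $\mathsf k(\Pi_xe',\Pi_ye)\simeq\mathsf k(e,e')$, $\mathsf k(e,\Pi_ye)\simeq\mathsf k(e,e)$ and $\mathsf k(\Pi_xe',e')\simeq\mathsf k(e',e')$. The derivative of $k_\tau$ along $\vec H$ is $\simeq0$.

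Each quantity in the left column below is the integral of $\phi(x)p(y)$ against a kernel. By \eqref{curl} and integration by parts, that kernel is $\simeq$ the right column:
$$\begin{array}{ll}
\frac12\langle\cC_\phi,k_\tau\cC_p\rangle&-\varrho^2\partial_\tau k_\tau+\varrho\,\mathsf k(e,e'),\\[3pt]
\langle\cJ_\phi,k_\tau\cJ_p\rangle&-\partial_\tau k_\tau+\mathsf k(e,e)+\mathsf k(e',e')-\varrho\,\mathsf k(e,e'),\\[3pt]
-\int_\Sigma\nabla\phi\cdot\nabla k_\tau p\qquad&\partial_\tau k_\tau-\mathsf k(e,e),\\[3pt]
-\int_\Sigma\nabla p\cdot\nabla k_\tau\phi&\partial_\tau k_\tau-\mathsf k(e',e').
\end{array}$$
The right column adds up to $\omega^2\partial_\tau k_\tau$. Multiply by $a(\tau)$ and integrate by parts in $\tau$.

All four quantities are $O(\tau^{-1/2})$ as $\tau\to0$, with a constant depending on $\Sigma$, $p$ and $\phi$, so the integrals converge. Since $\Sigma$ is smooth and embedded, $\iint k_\tau\omega^2\to0$ as $\tau\to0$, so there is no boundary term. The errors contribute at most $C\int_\Sigma\phi\,\Gamma p$. This proves Theorem \ref{tilt}. \qed

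\section{Proof of Theorem \ref{main}}\label{s5}

Suppose that $\lambda_1\le m/2+\delta$ with $0<\delta\le1$, and take $t_0,f,\Xi,\cR$ from Theorem \ref{extract}. We choose four constants depending only on $M$, in this order: $\gamma$ small, $\kappa$ small, $K$ a large power of $2$, and $\theta$ small. The constants $C,c$ may depend on $\gamma,\kappa,K$ once these are fixed, but \emph{never on $\theta$}. Constants written $C_0$ are also independent of $K$.

Put $t=\kappa t_0$, $P=(1+t\Lambda)^{-1}$ and $g=P^{-m-2}f$. The function
$$\Phi(s)=|s|-1+4\min\{(1-s)_+,\tfrac12\}$$
satisfies $|s-1|\le\Phi(s)\le3|s-1|$. For a level $z\in\mathbb R\setminus\{0\}$ define
$$u=\cH f/z,\qquad H_i=\cH P^i\Phi(g/z),\qquad H=H_{m+1}+H_{m+2},\qquad H_*=\sum_{i=1}^{m+3}H_i .$$
For $i\ge1$, the function $H_i$ is $C^1$ on $\Sigma$ and Lipschitz on $M$. Since $f=P^{m+2}g$ and $t\Lambda f=P^{m+1}g-P^{m+2}g$,
\begin{equation}\label{band}
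|u-1|\le H\ \text{ on }M,\qquad |t\Lambda u|\le H\ \text{ on }\Sigma .
\end{equation}
Fix a nonincreasing $C^1$ function $\chi$ with $\chi=1$ on $[0,\frac14]$ and $\chi(s)=(\frac12-s)_+^3$ for $s\ge\frac38$. Our cut-off functions are
$$p=\chi(H),\qquad p_*=\chi(H_*/\gamma).$$
We take $\gamma\le\frac14$, so that $p=1$ on the support of $p_*$.

\begin{lem}\label{harnack}
If $\gamma$ and $\kappa$ are smaller than a constant depending only on $M$, then for every $x\in\Sigma$ with $H_*(x)\le\gamma$ there is $r=r(x)\in(0,1]$ such that
\begin{enumerate}
\item[(i)] $H(y)\le\frac14$ and $|u(y)-u(x)|\le C(d/r)^{1/2}$ for all $y\in B_r(x)$;
\item[(ii)] $\Gamma_rp(x)\ge ct$.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof the constants do not depend on $\gamma$ or $\kappa$. Put $\mu=\sigma/t$.

By \eqref{mono}, \eqref{trace} and the Poincar\'e inequality on $M$, we have $1=\|f\|^2\le C\sigma(M)\langle f,\Lambda f\rangle$. (For the sphere this is the Steklov estimate of \cite{Z2}.) Hence $\mu(M)\ge c/\kappa$. So, for small $c_0$ and $\kappa$, the radius
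$$\rho=\inf\{s:\mu(B_s(x))\ge c_0s^{m-1}\}$$
is positive and at most $\operatorname{diam}M+1$. By \eqref{mono},
\begin{equation}\label{morrey}
\mu(B_s(y))\le Cc_0s^m/\rho\qquad(y\in B_{\rho/2}(x),\ s\le\rho/2).
\end{equation}

(i) Let $r=c\rho$ with $c$ small, and let $G$ be the Dirichlet Green function of $B_{4r}(x)$. By \eqref{morrey}, $\int_{B_{4r}(x)}|y-y'|^{1-m}d\mu(y')\le Cc_0$. The $3G$ inequality \cite{CZ,HS} says that
$$\frac{G(y,y')G(y',y'')}{G(y,y'')}\le C\big(|y-y'|^{1-m}+|y'-y''|^{1-m}\big).$$
So if $c_0$ is small, then $G(S\mu)\le S/2$ for every superharmonic $S\ge0$.

We have $-\Delta H_i=(H_{i-1}-H_i)\mu$. Thus $H_i=S_i-G(H_i\mu)$, where $S_i$ is the sum of $G(H_{i-1}\mu)$ and a nonnegative harmonic function. It follows that $S_i/2\le H_i\le S_i$. In particular $\int_{B_{3r}(x)}H_0\,d\mu\le C\gamma r^{m-1}$. For $2\le s<s'\le3$ and $1\le i\le m+3$, Harnack's inequality gives
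$$H_i(y)\le C_{s,s'}\gamma+C\int_{B_{s'r}(x)}|y-y'|^{1-m}H_{i-1}(y')\,d\mu(y'),\qquad y\in B_{sr}(x).$$
By \eqref{morrey} and Young's inequality, each use of this bound lowers the reciprocal of the exponent of $\mu$-integrability by $1/(m+1)$. Hence $H\le C\gamma$ on $B_{2r}(x)$. By \eqref{band}, $|\Delta u|\le\mu$ and $|u|\le2$ there. The potential of a measure satisfying \eqref{morrey} is $C^{1/2}$ at scale $r$, and (i) follows.

(ii) Let $F_s$ be the solution of the heat equation on $\Sigma$ whose initial value is the indicator function of $\{d\le\rho\}$, and put $F=F_{\rho^2}$. Then $0\le F\le1$ and $\int F\,d\mu\ge c_0\rho^{m-1}$. Since $\Delta^\Sigma d^2\le C$, we have $\int d^2F\,d\mu\le C\rho^2\int F\,d\mu$.

By \eqref{huisken}, $e^{-Cs}\sqrt{T-s}\,k_{T-s}F_s$ is nonincreasing in $s$ at each point of $M$. Hence $\int_{B_s}F\,d\mu\le C(s/\rho)^m\int F\,d\mu$ for every ball $B_s$.

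Let $G_\rho=(-\Delta+\rho^{-2})^{-1}$. Its kernel lies between $cd^{1-m}e^{-Cd/\rho}$ and $Cd^{1-m}e^{-cd/\rho}$. So a suitable multiple $\mu'$ of $F\mu$ satisfies
$$\mu'\le\mu,\qquad G_\rho\mu'\le\tfrac12,\qquad G_\rho\mu'(x)\ge c.$$
Let $\psi$ solve $(-\Delta+\rho^{-2})\psi=(1-\psi)\mu$, and let $\psi'$ solve the same equation with $\mu'$. By the maximum principle, $\psi\ge\psi'\ge G_\rho\mu'/2$.

On the other hand, $(-\Delta+\rho^{-2}+\mu)\psi=p\mu+(1-p)\mu$ and $1-p\le4H$. So $\psi\le G_\rho(p\mu)+4\cH PH$. Since $PH\le H_*$ and $G_\rho\le C\Gamma_r$, we get $c\le C\Gamma_rp(x)/t+4\gamma$. This proves (ii) for small $\gamma$.
\end{proof}

Fix $\gamma$. We will integrate over the levels with the measure $|z|\,dz$. Put $W=\{|u-1|\le\frac12\}\subset M$ and
$$e(z)=z^{-2}\Big(t^{-1}\int_W\cR^2+\int_{\Sigma\cap W}|\Xi|^2\Big),\qquad O_z=\{x\in\Sigma:H_*(x)\le\gamma/4\}.$$

\begin{lem}\label{levels}
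For a suitable $\kappa$,
\begin{equation}\label{mass}
\int\sigma(O_z)\,|z|\,dz\ge c,\qquad \int e(z)\,|z|\,dz\le C\delta^{1/4}.
\end{equation}
For each $z$ there are functions $\alpha\ge1$ on $\Sigma$ and $R\ge1_W\cR/|z|$ on $M$ such that
$$|\nabla p|\le p\alpha,\qquad|\nabla p_*|\le\sqrt{p_*}\,\alpha,\qquad|\nabla u|\le\alpha,$$
\begin{equation}\label{rep}
|\langle\cC_p,Z\rangle|+|\langle\cC_{p_*},Z\rangle|\le\int_MR(|DZ|+|Z|)+\int_\Sigma p\alpha|Z| .
\end{equation}
They satisfy $\int_MR^2\le Ct\,e(z)$ and $\int_\Sigma p\alpha^2\le E(z)$, where $\int E(z)\,|z|\,dz\le C$.
\end{lem}

\begin{proof}
Put $o(x)=\sum_{i=1}^{m+3}\big(P^i|g-g(x)|\big)(x)$. Then
$$\|o\|^2\le C\sum_i\langle g,(1-P^i)g\rangle\le Ct\langle g,\Lambda g\rangle\le C\kappa,$$
and $H_*\le C(o+|g-z|)/|z|$. So $x\in O_z$ whenever $o(x)$ and $|g(x)-z|$ are at most $c\gamma|g(x)|$. Since $\|g\|\ge1$, the first bound in \eqref{mass} holds for small $\kappa$, which we now fix. The second bound is Theorem \ref{extract}(d), because each point belongs to $W$ for a set of levels of bounded $dz/|z|$-measure.

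Let
$$E(z)=C\int_{\Sigma\cap W}(1+|\nabla u|^2)+C\sum_{i=1}^{m+3}\int_{\Sigma\cap\{H_i\le1/2\}}|\nabla H_i|^2 .$$
On $\Sigma$ we have $H_i=P^i|g|/|z|-1+4P^i\min\{(1-g/z)_+,\frac12\}$. Where $H_i\le\frac12$, the ratio $P^i|g|/|z|$ lies in $[\frac12,\frac32]$. By Proposition \ref{resolvent}, the last summand has Dirichlet integral at most $16z^{-2}\int_{\{1/2<g/z<1\}}|\nabla g|^2$. Hence $\int E\,|z|\,dz\le C(\|g\|^2+\|\nabla g\|^2)\le C$.

It remains to prove \eqref{rep}. Put $h=(\frac12-H)_+$ and $[Z]^2=\int_M(|DZ|^2+|Z|^2)+t^{-1}\int_\Sigma p|Z|^2$. Test $\Delta H\le H\sigma/t$ with $h^5|Z|^2$. Then test the equation for $u$ with $(u-1)h^6|Z|^2$, and use \eqref{band}. This gives
$$\int_M\big(h^4|DH|^2+h^6|Du|^2\big)|Z|^2\le C[Z]^2 .$$
So $(p/u)Z$ is supported in $W$ and has $H^1(M)$-norm at most $C[Z]$.

By \eqref{curl}, $\langle\cC_p,Z\rangle$ differs from $\langle\cC_u,(p/u)Z\rangle$ by at most $C\int_\Sigma(|\nabla p|+p|\nabla u|)|Z|$. Theorem \ref{extract}(c) therefore gives
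$$|\langle\cC_p,Z\rangle|\le C(te)^{1/2}[Z]+CE^{1/2}\Big(\int_\Sigma p|Z|^2\Big)^{1/2}.$$
The same proof applies to $p_*$, with $H_*/\gamma\ge H$ in place of $H$. The Hahn--Banach and Riesz theorems now give \eqref{rep}, with $\int_MR^2\le Cte$ and $\int_\Sigma p\alpha^2\le C(E+e)$. Finally we enlarge $R$ and $\alpha$ so that the pointwise bounds hold, using $\chi'^2\le C\chi$, and we replace $E$ by $C(E+e)$.
\end{proof}

From now on $z$ is fixed, and $\ell$ runs through $1,\frac12,\frac14,\dots$. Define on $M$
$$q_\ell=\frac{\Gamma_\ell p}{\theta t},\qquad \bar q_\ell(x)=\frac{\ell^{1-m}}{\theta t}\int_\Sigma\Big(1+\frac d\ell\Big)^{-m-2}p(y)\,d\sigma(y).$$
Then $\bar q_\ell\le C_0q_\ell$, and $(s/\ell)^3q_\ell\le q_s\le q_\ell$ for $s\le\ell$. Let
$$X_\ell=\{x\in\Sigma:H_*\le\gamma,\ \tfrac12\le q_\ell\le2K^3\},$$
and let $U_\ell$ be its $4\ell$-neighborhood in $M$. Since $q_\ell\to0$ uniformly as $\ell\to0$, only finitely many $X_\ell$ are nonempty.

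Let $\alpha^*$ be the centered maximal function of $\alpha$ with respect to $p\sigma$. Let $R^*$ be the maximal function of $R$ with respect to volume. By Besicovitch's covering theorem, $\int p(\alpha^*)^2\le C\int p\alpha^2$. Put
$$b_\ell=(1+\operatorname{dist}(\cdot,X_\ell)/\ell)^{-1},\qquad\alpha_\ell=\min\{\alpha^2,\alpha/\ell\}\ge1.$$
The error terms at scale $\ell$ will be bounded by
$$\cB_\ell=\int_\Sigma p\,\alpha_\ell b_\ell+\int_{\Sigma\cap U_\ell}\big(\alpha^2+(\alpha^*)^2\big)+\frac1{\theta t}\int_{U_\ell}(R^*)^2 .$$

\begin{lem}\label{scales}
Let $\theta$ be small, depending on $K$.
\begin{enumerate}
\item[(i)] If $x\in X_\ell$, then $\ell\le C\theta^{1/3}r(x)$. On $B_{10\ell}(x)$ we have $p=1$, $|u-1|\le\frac14$ and $|u-u(x)|\le C\theta^{1/6}$.
\item[(ii)] If $y\in U_\ell$ and $s\le\ell$, then
$$c\le\bar q_\ell(y)\le C,\qquad\sigma(B_s(y))\le C\theta t\,s^m/\ell,\qquad q_s(y)\le C_0(s/\ell)\bar q_\ell(y).$$
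\item[(iii)] The sets $U_\ell$ have bounded overlap, and $\sum_\ell\cB_\ell\le C(E+e/\theta)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{harnack}(ii), $2K^3\ge q_\ell(x)\ge c\theta^{-1}\min\{1,\ell/r(x)\}^3$. Together with Lemma \ref{harnack}(i), this proves (i).

If $y\in U_\ell$, then $p=1$ on $B_\ell(y)$. So \eqref{mono} gives $\sigma(B_s(y))\le C_0\theta t\,\bar q_\ell(y)s^m/\ell$. Splitting the integral for $q_s(y)$ at distance $\ell$ gives the last bound in (ii). With $s=\ell$, that bound shows that $c\le\bar q_\ell\le C$ on $X_\ell$. Since $\bar q_\ell(y)\le(1+d/\ell)^{m+2}\bar q_\ell(x)$ for all $x,y$, part (ii) follows, and so does
\begin{equation}\label{pinned}
b_\ell\le C\min\{\bar q_\ell,1/\bar q_\ell\}^{1/(m+2)} .
\end{equation}

If $y\in U_s\cap U_\ell$ and $s\le\ell$, then (ii) gives $s/\ell\ge c$. Thus the overlap is bounded, which controls the sums of the last two terms of $\cB_\ell$.

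For the first term, fix $y$ with $p(y)>0$. The first variation of the weighted submanifold $p\sigma$ in $\mathbb R^N$ is at most $Cp\alpha\,\sigma$. So $e^{C\alpha^*(y)s}s^{-m}\int_{B_s(y)}p\,d\sigma$ is nondecreasing in $s$, by the monotonicity formula. Hence
$$\bar q_s(y)\le C(s/\ell)\bar q_\ell(y)\qquad\text{for } s\le\ell\le1/\alpha^*(y).$$
By \eqref{pinned}, the sum of $b_\ell(y)$ over the scales $\ell\le1/\alpha^*(y)$ is bounded. Over the remaining scales, the sum of $\alpha/\ell$ is at most $2\alpha\alpha^*$. Therefore $\sum_\ell\alpha_\ell b_\ell\le C\alpha^2+2\alpha\alpha^*$, and (iii) follows.
\end{proof}

We drop the index $\ell$ when it is fixed. By Lemma \ref{scales}(ii), \eqref{trace} and the decay of $\Gamma$,
\begin{equation}\label{local}
\int_{\Sigma\cap U}|Z|^2\le C\theta t\|Z\|_\ell^2,\qquad
\frac1{\theta t}\int_{\Sigma\cap U}\Gamma(\cdot,y)+\frac1{\ell^2}\int_U\Gamma(\cdot,y)\le Cb_\ell(y).
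\end{equation}
Define the tilt at $x\in\Sigma$ by $\mathbf t(x)=(\theta t)^{-1}\int_\Sigma\widetilde\Gamma\omega^2p\,d\sigma(y)$. In the next lemma it is essential that the coefficient of $\mathbf t$ is less than $1$.

\begin{lem}\label{gradq}
If $\theta$ is small, then $|\nabla q|^2/q\le\frac34\mathbf t+C(\alpha^*)^2$ on $X_\ell$.
\end{lem}

\begin{proof}
We work at a point $x\in X_\ell$ with $\nabla q\ne0$. Let $\rho_\tau$, $w_\tau$, $I_\tau$ and $j_\tau$ be the integrals over $y\in\Sigma$, divided by $\theta t$, of
$$pk_\tau,\qquad pk_\tau\omega^2,\qquad p(\partial_\n k_\tau)^2/k_\tau,\qquad\nabla p\cdot\nabla k_\tau .$$
Thus $q=\int a\rho_\tau\,d\tau$ and $\mathbf t=\int(-a')w_\tau\,d\tau$. By \eqref{grad} and \eqref{huisken},
$$|\nabla\rho_\tau|\le C\alpha^*\rho_{2\tau}+\sqrt{w_\tau I_\tau},\qquad I_\tau\le\tau^{-1/2}\partial_\tau(\sqrt\tau\rho_\tau)+C_0\rho_\tau+|j_\tau| .$$
We claim that
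$$|j_\tau|\le C_0\rho_{2\tau}\min\{\alpha^*\tau^{-1/2},\,r(x)^{-2}\}.$$
The first bound follows from $|\nabla k_\tau|\le C_0\tau^{-1/2}k_{2\tau}$. For the second, take a cut-off function $\xi$ equal to $1$ on $B_{r/2}(x)$ and supported in $B_r(x)$, where $p=1$. Then $\theta t\,j_\tau=\int\nabla\xi\cdot\nabla k_\tau+\int(p-\xi)Lk_\tau$. Both integrands vanish for $d<r/2$, and both are at most $C_0r^{-2}pk_{2\tau}$.

Fix a small $\eta>0$ and let $s_0=\max\{\ell,\,q/(\eta|\nabla q|)\}$. There is $s\in[s_0,e^{1/\eta}s_0]$ with $s^2a(s^2)\rho_{s^2}\le\eta q$. If $s_0>\ell$ and $s\alpha^*>\eta$, then $|\nabla q|\le C\alpha^*q$ and we are done. Otherwise either $s\alpha^*\le\eta$, or $s\le e^{1/\eta}\ell\le\eta r(x)$ by Lemma \ref{scales}(i).

Put $\mathsf a=\frac23(\ell+\sqrt\tau)a$. Then $a^2/(-a')=\sqrt\tau\,\mathsf a$ and $-\mathsf a'=\frac23a/\sqrt\tau$. In both remaining cases, integration by parts and the bounds for $j_\tau$ give
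$$\int_0^{s^2}\frac{a^2}{-a'}I_\tau\,d\tau\le s\,\mathsf a(s^2)\rho_{s^2}+\frac23\int_0^{s^2}a\rho_\tau\,d\tau+C_0\eta q\le\Big(\frac23+C_0\eta\Big)q .$$
Also $\int_{s^2}^\infty a|\nabla\rho_\tau|\,d\tau\le C_0q/s\le C_0\eta|\nabla q|$. By the Cauchy--Schwarz inequality,
$$(1-C_0\eta)|\nabla q|\le C\alpha^*q+\big((\tfrac23+C_0\eta)q\,\mathbf t\big)^{1/2}.$$
Since $q\le 2K^3$, the lemma follows for small $\eta$.
\end{proof}

\begin{lem}\label{curlpot}
There is a continuous field $Z$, equal to $\Gamma\cC_p$ on $X_\ell$ and supported in the $\ell$-neighborhood of $X_\ell$, such that $\|Z\|_\ell^2\le C\theta t\,\cB_\ell$.
\end{lem}

\begin{proof}
Take cut-off functions $\xi_0$ and $\xi_1$ with gradients at most $C/\ell$. The first equals $1$ on $X_\ell$ and is supported in its $\ell$-neighborhood. The second equals $1$ on its $2\ell$-neighborhood and is supported in $U$. Put $Z=\xi_0\Gamma\cC_p$.

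By \eqref{rep}, \eqref{local} and \eqref{mapping}, $\|\Gamma(\xi_1\cC_p)\|_\ell^2\le C\theta t\,\cB_\ell$.

Let $Z'=\Gamma((1-\xi_1)\cC_p)$. At a point of the support of $\xi_0$, only distances $d\ge\ell$ contribute to $Z'$. So $|Z'|+\ell|DZ'|$ is at most $C\theta t/\ell$ by \eqref{curl}, and at most $C\ell R^*+C\Gamma(p\alpha)$ by \eqref{rep}. Moreover
$$\min\{\Gamma(p\alpha),\theta t/\ell\}^2\le C\theta t\,\Gamma(p\alpha_\ell).$$
To see this, use the Cauchy--Schwarz inequality and $\Gamma p\le C\theta t$ for the part where $\alpha\le1/\ell$. For the other part, use the product of the two entries of the minimum. Integrating over the support of $\xi_0$ and using \eqref{local}, we get $\|\xi_0Z'\|_\ell^2\le C\theta t\,\cB_\ell$.
\end{proof}

We now choose the function $\phi$ in Theorem \ref{tilt}. Let $\beta_0$ be smooth and nondecreasing, with $\beta_0=0$ on $[0,\frac12]$ and $\beta_0=1$ on $[1,\infty)$. Put
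$$\beta(s)=\beta_0(s)^2s^{-5/4},\qquad\beta_1(s)=1-\beta_0(s/2),$$
$$w=\beta(q_\ell)\,\beta_1(q_{\ell/K})^2,\qquad\phi_\ell=p_*w .$$
Then $\phi_\ell$ is supported in $X_\ell$. We have $\beta'\ge-\frac54\beta/s$ and $\beta'^2\le C_0\beta$. Let $\cT_\ell=\int_\Sigma\phi_\ell\,\mathbf t$.

\begin{lem}\label{tiltbound}
If $K$ is large and $\theta$ is small, then $\sum_\ell\big(\cT_\ell+\|\nabla\phi_\ell\|^2\big)\le C(E+e/\theta)$.
\end{lem}

\begin{proof}
Write $q_-=q_{\ell/K}$, and put
$$\cD_\ell=\int_\Sigma\phi\,\frac{|\nabla q|^2}q,\qquad\mathcal E_\ell=\int_\Sigma p_*\,q\beta(q)\,\beta_1'(q_-)^2|\nabla q_-|^2 .$$
Then
\begin{equation}\label{gradphi}
\|\nabla\phi\|^2+\|p_*\nabla w\|^2\le C(\cD_\ell+\mathcal E_\ell+\cB_\ell).
\end{equation}
We divide the inequality of Theorem \ref{tilt} by $\theta t$ and estimate its terms. Let $\eta>0$ be a small absolute constant.

\emph{The curl terms.} On the $\ell$-neighborhood of $X_\ell$,
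$$|Dq|+|Dq_-|\le\frac C\ell+\frac C{\theta t}\int_{\{d<\ell\}}d^{-m}\,d\sigma .$$
By Lemma \ref{scales}(ii) and H\"older's inequality, $Dw$ therefore has bounded $L^{m+1}$-norm on each ball of radius $\ell$ in that neighborhood. Sobolev's inequality gives $\|wZ\|_\ell\le C\|Z\|_\ell$ for the field $Z$ of Lemma \ref{curlpot}.

By \eqref{curl}, $\langle\cC_\phi,Z\rangle$ differs from $\langle\cC_{p_*},wZ\rangle$ by at most $C\int_\Sigma p_*|\nabla w||Z|$. Since $\cJ$ is a trace of $\cC$, the term with $\cJ$ has the same form. So \eqref{rep}, \eqref{local} and \eqref{gradphi} bound the first two terms by
$$C\cB_\ell+C\|p_*\nabla w\|\cB_\ell^{1/2}\le\eta(\cD_\ell+\mathcal E_\ell)+C\cB_\ell .$$

\emph{The term with $\nabla\phi$.} From $\beta'\ge-\frac54\beta/s$ and Young's inequality,
$$-\int_\Sigma\nabla\phi\cdot\nabla q\le(\tfrac54+\eta)\cD_\ell+C_0\mathcal E_\ell+C\cB_\ell .$$

\emph{The term with $\nabla p$.} The supports of $\nabla p$ and $\phi$ are at distance at least $\ell$. By \eqref{grad},
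$$\int_\Sigma|\nabla p||\nabla\Gamma\phi|\le\int_\Sigma|\nabla\phi|\,\Gamma(p\alpha)+C\iint_{\{d\ge\ell\}}\phi(x)\,p(y)\alpha(y)\,\Gamma\Big(\frac\omega d+1\Big).$$
In the first integral, $\Gamma(p\alpha)\le C\theta t\alpha^*$. In the second,
$$C\alpha\Gamma(\omega/d+1)\le\eta\widetilde\Gamma\omega^2+C\alpha_\ell\Gamma .$$
This follows from Young's inequality if $\alpha\le1/\ell$, and from $\omega/d+1\le2/\ell$ otherwise. So the term contributes at most $\eta(\cT_\ell+\cD_\ell+\mathcal E_\ell)+C\cB_\ell$.

The last term of Theorem \ref{tilt} contributes at most $C\cB_\ell$. Altogether,
$$(1-\eta)\cT_\ell\le(\tfrac54+3\eta)\cD_\ell+C_0\mathcal E_\ell+C\cB_\ell .$$
Lemma \ref{gradq} gives $\cD_\ell\le\frac34\cT_\ell+C\cB_\ell$. Since $\frac54\cdot\frac34<1$, we obtain
\begin{equation}\label{hole}
\cT_\ell+\cD_\ell\le C_0\mathcal E_\ell+C\cB_\ell .
\end{equation}

At a point where the integrand of $\mathcal E_\ell$ is nonzero, we have $1\le q_-\le2$. Such a point lies in $X_\ell\cap X_{\ell/K}$. By Lemma \ref{scales}(ii), $q\ge K/C_0$ there, and $q_{\ell/K^2}\le C_0/K\le1$. Hence $q\beta(q)\le C_0K^{-1/4}$ and $\phi_{\ell/K}=p_*q_-^{-5/4}$ at that point. It follows that
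$$\mathcal E_\ell\le C_0K^{-1/4}\cD_{\ell/K}.$$
Now sum \eqref{hole} over the finitely many scales, and take $K$ so large that the terms $\mathcal E_\ell$ are absorbed. Lemma \ref{scales}(iii) and \eqref{gradphi} finish the proof.
\end{proof}

Fix $K$. So far we have not used the equation in Theorem \ref{extract}(a). Put
$$\Psi=\frac{\ell^{1-m}}{\theta t}\,\beta_1(2d/\ell)^2,\qquad\Theta_\ell=\Psi\phi_\ell .$$
The kernel $\Psi$ vanishes for $d\ge\ell$. By Lemma \ref{scales}(ii), $\Theta_\ell\le C$, and $\Psi$ is bounded from $L^2(X_\ell)$ to $L^2(\Sigma)$.

\begin{lem}\label{upper}
$\sum_\ell\int_\Sigma\Theta_\ell\le C\theta^{1/12}E+C\theta^{-2}e$.
\end{lem}

\begin{proof}
Put $\vartheta=\theta^{1/6}$ and
$$\mathcal S=\cT_\ell+\|\nabla\phi\|^2+\cB_\ell,\qquad e_\ell=\frac1{\theta t}\int_UR^2+z^{-2}\int_{\Sigma\cap U}|\Xi|^2 .$$

Let $b$ be a vector field supported in $X_\ell$. Let $Y$ be the projection of $\Psi b$ to $TM$. It is supported in $U\subset W$. By Lemma \ref{scales}(ii) and the Cauchy--Schwarz inequality, $\|Y\|_\ell^2\le C\|b\|^2/\theta t$. So Theorem \ref{extract}(c) gives
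\begin{equation}\label{average}
\Big|\int_\Sigma\nabla u\cdot\Psi b\Big|\le Ce_\ell^{1/2}\|b\| .
\end{equation}

Define
$$\Omega(x)=\frac{\ell^{-m-1}}{\theta t}\int_{\Sigma\cap B_\ell(x)}\phi\,(\omega^2+\ell^2)\,d\sigma(y).$$
The lower bound for $\widetilde\Gamma$ gives $\int_\Sigma\Omega\le C\mathcal S$. By \eqref{grad} and the Cauchy--Schwarz inequality,
\begin{equation}\label{gradtheta}
|\nabla\Theta-(\Psi\nabla\phi)^\top|\le C\sqrt{\Theta\Omega}.
\end{equation}

We first test Theorem \ref{extract}(a) with
$$\xi(x)=u\Theta-\Psi(u\phi)=\int_\Sigma\Psi\,\phi(y)\big(u(x)-u(y)\big)\,d\sigma(y).$$
By Lemma \ref{scales}(i), $|u(x)-u(y)|\le C\vartheta$ in this integral. Apply \eqref{grad} to the function $\phi\cdot(u(x)-u)$, with $x$ frozen. This gives
$$|\xi|\le C\vartheta\Theta,\qquad\big|\nabla\xi-\Theta\nabla u+(\Psi(\phi\nabla u))^\top\big|\le C\vartheta\big(\Psi|\nabla\phi|+\sqrt\Omega\big).$$
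In particular $\|\nabla\xi\|^2\le C\mathcal S$. Using \eqref{average} with $b=\phi\nabla u$, we obtain
$$I:=\int_\Sigma\Theta|\nabla u|^2\le C\vartheta\mathcal S+C\sqrt{e_\ell\mathcal S}.$$

Next we test Theorem \ref{extract}(a) with $\Theta$. We have $u\ge\frac12$ on its support. So \eqref{gradtheta} and \eqref{average} give
$$\frac m4\int_\Sigma\Theta\le C\sqrt{I\mathcal S}+C\sqrt{e_\ell\mathcal S}\le C\vartheta^{1/2}\mathcal S+C\vartheta^{-3/2}e_\ell .$$
Sum over $\ell$, using Lemma \ref{tiltbound}, Lemma \ref{scales}(iii) and $\sum_\ell e_\ell\le Ce/\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x\in O_z$. Then $p_*(x)=1$, and $q_1(x)\ge c/\theta>8$ by Lemma \ref{harnack}(ii). Since $q_{\ell/2}\ge q_\ell/8$ and $q_\ell\to0$, there is a scale with $1\le q_\ell(x)\le8$. At this scale $x\in X_\ell$ and $q_{\ell/K}(x)\le C_0/K\le1$. Hence $\phi_\ell(x)\ge c$.

For $\eta>0$, let $X_\ell'$ be the set of points $x\in X_\ell$ with $\sigma(B_{\ell/2}(x))<\eta\,\theta t\,\ell^{m-1}$. It is covered by at most $C\ell^{-m-1}\operatorname{Vol}(U_\ell)$ balls of radius $\ell/2$ centered in $X'_\ell$. Since $q_\ell\ge c$ on $U_\ell$, the bound \eqref{local} gives
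$$\sigma(X_\ell')\le C\eta\,\ell^{-2}\int_{U_\ell}\Gamma p\le C\eta\int_\Sigma p\,b_\ell\le C\eta\,\cB_\ell .$$
On the other hand, $\int_\Sigma\Theta_\ell\ge\eta\int_{X_\ell\setminus X_\ell'}\phi_\ell$. Therefore
$$\sigma(O_z)\le C\eta\sum_\ell\cB_\ell+\frac C\eta\sum_\ell\int_\Sigma\Theta_\ell .$$
Take $\eta=\theta^{1/24}$. Lemmas \ref{scales} and \ref{upper} give
$$\sigma(O_z)\le C\theta^{1/24}E(z)+C\theta^{-3}e(z).$$
Integrating against $|z|\,dz$ and using Lemma \ref{levels}, we arrive at
$$c\le C\theta^{1/24}+C\theta^{-3}\delta^{1/4}.$$
Here $c$ and $C$ depend only on $M$, and not on $\theta$. Fix $\theta$ so small that the preceding lemmas apply and $C\theta^{1/24}\le c/2$. Then $\delta\ge(c\theta^3/2C)^4$, a positive constant depending only on $M$. This proves Theorem \ref{main}. Theorem \ref{sphere} is the case $M=S^{m+1}$.
\end{proof}

\end{document}
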